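\documentclass[12pt]{amsart}
\usepackage[body={17cm,21cm}]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\BA}{\mathbb A}
\newcommand{\BF}{\mathbb F}
\newcommand{\BG}{\mathbb G}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CB}{\mathcal B}
\newcommand{\CG}{\mathcal G}
\newcommand{\CM}{\mathcal M}
\newcommand{\CU}{\mathcal U}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\RA}{\mathbf A}
\newcommand{\Af}{\mathbf A^{\infty}}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\SA}{\textbf{(SA)}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
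\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}

\begin{document}

\title[Failure of arithmetic purity]{Failure of arithmetic purity of strong approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a negative answer to Wittenberg's question on the arithmetic purity of strong approximation. More precisely, we prove that
\begin{enumerate}
\item for every finite set $S$ of places of $\BQ$ containing $\infty$, there is a smooth affine variety over $\BQ$ which satisfies strong approximation off $S$, and which loses this property when a smooth closed subvariety of prescribed codimension $c\geqslant 2$ is removed;
\item every recursively enumerable subset of $\BZ^n$ that meets all residue classes is the image of the integral points of a smooth affine variety satisfying strong approximation off $\infty$.
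\end{enumerate}
In particular, strong approximation and its purity are both undecidable. The proof uses descent and $p$-adic dynamics on a family of Markoff-type surfaces to impose Diophantine conditions which congruences cannot detect.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
A variety over a number field satisfies \emph{strong approximation off} a finite set of places $S$ when its rational points are dense in its adelic points, the components in $S$ being ignored. For an affine variety over $\BQ$ and $S=\{\infty\}$, this is a Chinese Remainder Theorem for the integral points of all its models. The basic examples are affine spaces and, by the theorem of Kneser and Platonov, semisimple simply connected groups with no simple factor compact over $S$ (cf. \cite[Thm.~7.12]{PR}).

Removing a divisor can destroy this property, as the inclusion $\BG_{\mathrm m}\subset\BA^1$ shows. The usual obstructions come from finite \'etale covers \cite{Min} and from the Brauer group. On a smooth variety, neither changes when a closed subset of codimension at least two is removed. This led Wittenberg to ask the following question in 2014 (cf. \cite[Problem~6]{AIM}, \cite[Question~2.11]{Wit} and \cite[Question~1.2]{CH}).

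\begin{ques}\label{q:purity}
Suppose that a smooth variety $X$ over a number field satisfies strong approximation off $S$, and let $Z\subset X$ be closed of codimension at least $2$. Must $X\setminus Z$ satisfy strong approximation off $S$?
\end{ques}

A positive answer is called \emph{arithmetic purity} for $X$. It was proved for affine spaces by Wei \cite{Wei} and by Cao and Xu \cite{CX}, and for quasi-split semisimple simply connected groups by Cao, Liang and Xu \cite{CLX}. Cao and Huang \cite{CH} treated isotropic simple groups, spin groups and affine quadrics, and their article is our starting point. Quantitative versions for quadrics are in \cite{BHB,CH2}. More recent positive results, some of them with Brauer--Manin obstruction, concern toric varieties \cite{ChS,WXZ}, complete intersections of large dimension \cite{Zh1}, and del Pezzo surfaces and cubic hypersurfaces \cite{Zh2}.

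The variant of the question with Brauer--Manin obstruction fails for $\BA^1\times\BG_{\mathrm m}$ over $\BQ$ \cite[Ex.~5.2]{CX}. That variety does not itself satisfy strong approximation, and the variant is posed in \cite[Question~1.2]{CLX} under hypotheses which exclude it. To our knowledge no counterexample to either question has been given, and both are stated as open in \cite{Zh2}. The purpose of this article is to show that both have a negative answer.

\subsection{Notation and terminology}
We work over $\BQ$. We write $\RA$ for the ring of adeles, $\RA^S$ for the adeles without components in $S$, and $\Af=\Zh\otimes\BQ$ for the finite adeles. For a finite set of primes $\Sigma$ we put $\BQ_\Sigma:=\prod_{p\in\Sigma}\BQ_p$, and $\BZ[1/\Sigma]$ is the ring of rational numbers integral outside $\Sigma$. Script letters denote schemes of finite type over $\BZ$, and the corresponding roman letters denote their generic fibres. Geometrically integral schemes are non-empty.

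\begin{defi}
A variety $X$ satisfies \emph{strong approximation off $S$}, or \SA{} off $S$, if $X(\BQ)$ is dense in the image of $X(\RA)$ in $X(\RA^S)$.
\end{defi}

This property is preserved when $S$ is enlarged. If $X(\BR)\neq\varnothing$, then \SA{} off $\infty$ means that $X(\BQ)$ is dense in $X(\Af)$.

\subsection{Main results}
Our first theorem answers Question \ref{q:purity}.

\begin{thm}\label{thm:main}
Let $S$ be a finite set of places of $\BQ$ containing $\infty$, and let $c\geqslant2$. There exist a smooth affine geometrically integral variety $X$ over $\BQ$ and a smooth closed subvariety $Z\subset X$ of codimension $c$ such that $X$ satisfies \SA{} off $S$ and $X\setminus Z$ does not.
\end{thm}

For $S=\{\infty\}$ even the integral Hasse principle is lost, and no \'etale Brauer--Manin obstruction accounts for this.

\begin{thm}\label{thm:hasse}
Let $c\geqslant2$. There exist an affine scheme $\CX$ of finite type over $\BZ$ and a morphism $f:\CX\to\BA^c_\BZ$, smooth and surjective over $\BQ$, with the following properties, where $\CU:=\CX\setminus f^{-1}(0)$.
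\begin{enumerate}
\item[(i)] The variety $X$ is geometrically rational, has rational points, and satisfies \SA{} off $\infty$.
\item[(ii)] The scheme $\CU$ has points over $\BR$ and over every $\BZ_p$, but $\CU(\BZ)=\varnothing$.
\item[(iii)] The varieties $X$ and $U$ are geometrically simply connected, and $\Br(X)=\Br(U)=\Br(\BQ)$.
\end{enumerate}
\end{thm}

\begin{rems}\hfill
\begin{enumerate}
\item In concrete terms, the $c$ components of $f$ have a common prime factor at every integral point of $\CX$. Yet for each $N\geqslant 1$ there are integral points at which they are all prime to $N$.
\item By (i) and (iii), $\Pic(X_{\overline\BQ})$ is finitely generated and $\overline\BQ[X]^\times=\overline\BQ^\times$. So Theorem \ref{thm:hasse} also answers \cite[Question~1.2]{CLX} in the negative.
\item Our varieties have large dimension, and the construction uses both their affineness and the real place. We prove nothing about proper varieties, about sets $S$ not containing $\infty$, or about other number fields.
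\end{enumerate}
\end{rems}

Both theorems follow from the next one. It says that the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat} can be made compatible with strong approximation.

\begin{thm}\label{thm:re}
Let $A\subset\BZ^n$ be recursively enumerable. There exist an affine scheme $\CX$ of finite type over $\BZ$ and a morphism $f:\CX\to\BA^n_\BZ$ with the following properties.
\begin{enumerate}
\item[(i)] The morphism $X\to\BA^n_\BQ$ is smooth with geometrically integral fibres, and $X$ is geometrically rational. For each $u\in\BZ^n$, the fibre $\CX_u$ has points over $\BR$ and over every $\BZ_p$.
\item[(ii)] We have $f(\CX(\BZ))=A$.
\item[(iii)] For $u\in\BQ^n$, the fibre $X_u$ satisfies \SA{} off $\infty$ if and only if $u\in A$ or $u\notin\BZ^n$.
\item[(iv)] The variety $X$ satisfies \SA{} off $\infty$ if and only if $A$ is dense in $\Zh^n$.
\end{enumerate}
Equations for $\CX$ and $f$ can be computed from a program enumerating $A$.
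\end{thm}

\begin{cor}\label{cor:undec}\hfill
\begin{enumerate}
\item[(i)] No algorithm decides whether a smooth affine geometrically integral variety over $\BQ$ satisfies \SA{} off $\infty$.
\item[(ii)] No algorithm decides, given such a variety $X$ which satisfies \SA{} off $\infty$ and a closed subvariety $Z$ of codimension $2$, whether $X\setminus Z$ satisfies \SA{} off $\infty$.
\item[(iii)] There is $f:\CX\to\BA^1_\BZ$ as in Theorem \ref{thm:re}~(i), with $X$ satisfying \SA{} off $\infty$, such that for every $r$ the points of $\CX(\BZ)$ where $f$ has at most $r$ prime factors lie in finitely many fibres.
\end{enumerate}
\end{cor}

\begin{rem}
For anisotropic groups, the proof of purity in \cite{CH} relies on almost-prime values produced by the affine sieve. Part (iii) shows that strong approximation alone does not provide such values. Without the requirement of strong approximation, the use of Matiyasevich's theorem to produce varieties as in (iii) goes back to Bourgain, Gamburd and Sarnak \cite{BGS1}.
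\end{rem}

\subsection{Strategies and organization of the paper}
The set of pairs with a common factor is dense in $\Zh^2$, and it is defined by $u_1=dy_1$, $u_2=dy_2$, $d\geqslant2$. This does not give a counterexample directly, because $d$ is a regular function and the locus $u_1=u_2=0$ contains the divisor $d=0$. We therefore arrange that the witnesses $d,y_1,y_2$ are not functions on the variety.

To this end we construct in Section \ref{se:hidden} a variety with a rational function $\varphi$ whose value at an integral point is, up to a controlled error, an integer. This integer is a coordinate of the point reached by descent on a Markoff-type surface. We show that it can be prescribed independently of all congruence conditions on the initial point. The input for this is a transitivity theorem modulo primes, proved in Section \ref{se:modp}.

An equation among such hidden integers can be expressed by inequalities among their approximations. A similar use of approximate integers appears in Poonen's work \cite{Poo} on Hilbert's tenth problem. In Section \ref{se:ineq} we impose inequalities by means of quadric fibrations, which preserve strong approximation. There we also use binary quadratic forms to handle adelic points with denominators. Theorem \ref{thm:re} is proved in Section \ref{se:re}, and the other results are deduced in Section \ref{se:purity}.

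\subsection{Some more notation and conventions}
The letters $p,q$ denote primes. Constants implied by $O(\cdot)$ and $\ll$ are absolute, apart from a possible dependence on an arbitrarily small $\varepsilon>0$. We write $\BZ_p\langle n_1,\dots,n_r\rangle$ for the ring of power series over $\BZ_p$ whose coefficients tend to $0$. Hensel's lemma applies to such series. Smooth morphisms induce open maps on $\BQ_p$-points, and we use this without comment.

\section{Markoff-type surfaces modulo primes}\label{se:modp}

\subsection{Main result}
Let $\CY\subset\BA^7_\BZ$ be the hypersurface
\begin{equation}\label{eq:markoff}
x_1^2+x_2^2+x_3^2+a_1x_2x_3+a_2x_1x_3+a_3x_1x_2=s\,x_1x_2x_3 .
\end{equation}
We regard it as a family of surfaces with parameters $(a_1,a_2,a_3,s)$. For $s=3+a_1+a_2+a_3$ it was studied by Gyoda and Matsushita \cite{GM}. In this section $\{i,j,k\}=\{1,2,3\}$. The Vieta involution $\sigma_i$ replaces $x_i$ by the other root $x_i'$ of \eqref{eq:markoff}, so that
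\begin{equation}\label{eq:vieta}
x_i+x_i'=sx_jx_k-a_jx_k-a_kx_j,\qquad x_ix_i'=x_j^2+x_k^2+a_ix_jx_k .
\end{equation}
The free product $\Gamma:=\langle\sigma_1\rangle*\langle\sigma_2\rangle*\langle\sigma_3\rangle$ acts on $\CY$. It fixes the parameters and the locus $x:=(x_1,x_2,x_3)=0$. Put
$$t_i:=sx_i-a_i,\qquad \tau:=\sigma_3\sigma_1 .$$
Once $x_i$ and the parameters are fixed, $\sigma_k\sigma_j$ is an affine transformation of the $(x_j,x_k)$-plane. Its linear part has determinant $1$ and trace $t_i^2-2$.

Put $b:=a_2+2$ and
\begin{align*}
D_i(T)&:=T^2+a_ja_kT+a_j^2+a_k^2-4 &&(i=1,2,3),\\
L_j(T)&:=b\bigl((a_j^2-4)b-4(a_1+a_3)(T+a_j)\bigr) &&(j=1,3),
\end{align*}
and define
$$\Delta:=s\,(a_1+a_3)\prod_{i=1}^3(a_i^2-4)\prod_{j=1,3}\disc_T\bigl((T^2-4)D_j(T)L_j(T)\bigr)\in\BZ[a_1,a_2,a_3,s].$$
This polynomial is not zero. Indeed $D_j(\pm2)=(a_i\pm a_k)^2$ and $\disc D_j=(a_i^2-4)(a_k^2-4)$. Moreover the root of $L_j$ varies with $a_j$, while the roots of $(T^2-4)D_j$ do not.

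\begin{thm}\label{thm:modp}
There is an absolute constant $p_0$ with the following property. Let $p\geqslant p_0$, and fix parameters in $\BF_p$ with $\Delta\neq0$. Let $E$ be the set of solutions $x\in\BF_p^3\setminus\{0\}$ of \eqref{eq:markoff}, and let $\Pi\subset E$ be the subset where $t_2=2$.
\begin{enumerate}
\item[(i)] The set $\Pi$ is non-empty. For $P\in\Pi$, the function $n\mapsto x_1(\tau^nP)$ is a polynomial of degree exactly $2$ over $\BF_p$.
\item[(ii)] Every normal subgroup of $\Gamma$ which contains $\tau^m$ for some $m$ prime to $p$ acts transitively on $E$.
\end{enumerate}
\end{thm}

\begin{rem}
The transitivity of $\Gamma$ itself for large $p$ is due to Kingsbury-Neuschotz \cite{KN}. It builds on the method of Bourgain, Gamburd and Sarnak \cite{BGS2} and on Lemma \ref{lem:div} below. We need uniformity in the parameters and the statement for normal subgroups, so we give a full proof. Steps II and III of that proof follow the method of \cite{BGS2}.
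\end{rem}

For the rest of this section $p$ is large and $\Delta\ne0$. After replacing $x$ by $sx$ we may assume that $s=1$.

\subsection{The size of an orbit}
The next lemma is due to de Courcy-Ireland, Litman and Mizuno \cite{dCLM}. They adapt Martin's proof \cite{Mar} of a theorem of Chen \cite{ChW}. We recall the short argument.

\begin{lem}\label{lem:div}
The cardinality of every $\Gamma$-orbit $O\subset E$ is divisible by $p$.
\end{lem}

\begin{proof}
At most one coordinate of a point of $E$ vanishes. So $O$ is the disjoint union of $O^*:=O\cap\{x_1x_2x_3\neq0\}$ and the three sets $O_i:=O\cap\{x_i=0\}$. On $O^*\cup O_i$ define
$$f_i:=\frac{x_i-x_i'}{x_jx_k}=\frac{2x_i}{x_jx_k}+\frac{a_j}{x_j}+\frac{a_k}{x_k}-1 .$$
This set is stable under $\sigma_i$, and $f_i\circ\sigma_i=-f_i$. Hence $f_i$ sums to $0$ over it.

On $O^*$ we have $f_1+f_2+f_3=-1$ by \eqref{eq:markoff}. On $O_i$ the ratio $r=x_k/x_j$ satisfies $r^2+a_ir+1=0$, so $r^2\ne1$. By \eqref{eq:vieta}, $\sigma_k\sigma_j$ multiplies $(x_j,x_k)$ by $r^2$. Therefore $1/x_j$ and $1/x_k$ sum to $0$ over $O_i$, and $f_i$ sums to $-\#O_i$ there. Adding up, we get $0=-\#O^*-\sum_i\#O_i=-\#O$ in $\BF_p$.
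\end{proof}

\subsection{Conic fibres}\label{se:conic}
Fix $i$ and $c\in\BF_p$, and put $t:=c-a_i$. The fibre $x_i=c$ is the conic
$$x_j^2+x_k^2-t\,x_jx_k+c(a_kx_j+a_jx_k)+c^2=0 .$$
Suppose that $t^2\neq4$, and write $t=\lambda+\lambda^{-1}$ with $\lambda\in\BF_{p^2}$. The centre of the conic has coordinates $m_j=c(2a_k+ta_j)/(t^2-4)$ and $m_k=c(2a_j+ta_k)/(t^2-4)$. In the coordinates $\xi,\eta$ defined by
$$x_j=m_j+\xi+\eta,\qquad x_k=m_k+\lambda\xi+\lambda^{-1}\eta,$$
its equation becomes
\begin{equation}\label{eq:kappa}
\xi\eta=\kappa:=\frac{c^2D_i(t)}{(t^2-4)^2}.
\end{equation}
The involution $\sigma_k$ exchanges $\xi$ and $\eta$, and $\sigma_k\sigma_j$ sends $(\xi,\eta)$ to $(\lambda^2\xi,\lambda^{-2}\eta)$. Let $\ord(t)$ be the order of $\lambda^2$. It divides $(p-1)/2$ if $t^2-4$ is a square, and $(p+1)/2$ otherwise. If $\kappa\neq0$, then on the conic
\begin{equation}\label{eq:tj}
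t_j=\gamma_j+\xi+\kappa/\xi,\qquad \gamma_j:=m_j-a_j .
\end{equation}

For $j=1,3$ let $R_j\subset\overline\BF_p$ be the set of the five roots of $(T^2-4)D_jL_j$, and let $R_2:=\{\pm2\}$. We call $c$ a \emph{good value of $x_i$} if $t^2\ne4$, $\kappa\neq0$, and $\gamma_j\pm2\sqrt\kappa\notin R_j$ for both $j\neq i$.

\begin{lem}\label{lem:good}
For each $i$, all but at most $25$ values of $x_i$ are good.
\end{lem}

\begin{proof}
The first two conditions exclude at most $5$ values. If the third fails, then over $\overline\BF_p$ the conic has a point fixed by $\sigma_k$ with $x_j=c'\in a_j+R_j$. So the discriminant of \eqref{eq:markoff} with respect to $x_k$ vanishes there:
$$(cc'-a_ic'-a_jc)^2-4(c^2+c'^2+a_kcc')=0 .$$
As a polynomial in $c$, the left side has degree at most $2$. It is not zero, since its constant term is $(a_i^2-4)c'^2$, and for $c'=0$ it equals $(a_j^2-4)c^2$. There are at most $10$ pairs $(j,c')$, so at most $20$ further values are excluded.
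\end{proof}

\subsection{The Corvaja--Zannier estimate}
We use the following form of \cite[Thm.~2]{CZ}.

\begin{thm}[Corvaja--Zannier]\label{thm:CZ}
Let $C$ be a smooth projective irreducible curve of genus $g$ over $\overline\BF_p$. Let $u,v$ be rational functions on $C$ which have non-zero differentials and are multiplicatively independent modulo constants. Let $n_0$ be the number of points which are a zero or a pole of $u$ or $v$, and put $\chi:=n_0+2g-2$. Then
$$\#\{P\in C:u(P)=v(P)=1\}\ll\max\Bigl((\chi\deg u\deg v)^{1/3},\ \frac{\deg u\deg v}{p}\Bigr).$$
\end{thm}

\subsection{Proof of Theorem \ref{thm:modp}}\hfill

\textbf{Step I: The parabolic conic.}

The set $\Pi$ is the fibre $x_2=b$, and $b\neq0$. With $\delta:=x_3-x_1$ its equation is
$$\delta^2+a_1b\,\delta+b^2+b(a_1+a_3)x_1=0 .$$
So $\delta$ identifies $\Pi$ with $\BF_p$, and $x_1$ is a polynomial of degree $2$ in $\delta$. The involutions $\sigma_1$ and $\sigma_3$ act by $\delta\mapsto a_3b-\delta$ and $\delta\mapsto-a_1b-\delta$. Hence $\tau$ is the translation by $-b(a_1+a_3)\neq0$. This proves (i), and shows that $\tau$ permutes $\Pi$ in a single cycle of length $p$.

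For $j\in\{1,3\}$, the discriminant of the equation of $\Pi$ with respect to $x_{4-j}$ is $L_j(t_j)$. Therefore
\begin{equation}\label{eq:meetPi}
\text{$t_j$ takes the value $t\in\BF_p$ on $\Pi$}\iff\text{$L_j(t)$ is a square in $\BF_p$}.
\end{equation}

\textbf{Step II: Finding a rotation of large order.}

Let $O\subset E$ be a $\Gamma$-orbit. By Lemma \ref{lem:div}, some coordinate takes at least $p^{1/3}$ values on $O$. Among the pairs $(P,i)$ with $P\in O$ and $x_i(P)$ good, choose one for which $w:=\ord(t_i(P))$ is maximal. At most $2w^2$ elements $t$ satisfy $\ord(t)\leqslant w$, so Lemma \ref{lem:good} gives $w\geqslant p^{1/7}$. We claim that
\begin{equation}\label{eq:wlarge}
w\geqslant p^{3/4}.
\end{equation}

Choose $j\in\{1,3\}$ different from $i$, and use the notation of \S\ref{se:conic} for the conic through $P$. Let $\xi_0:=\xi(P)$, and let $O'\subset O$ be the orbit of $P$ under $\sigma_k\sigma_j$. It consists of the $w$ points with $(\xi/\xi_0)^w=1$. The coordinate $x_j$ takes each value at most twice on $O'$, so it is good at $w-50$ or more points of $O'$. At each of these, $w':=\ord(t_j)$ divides $p^2-1$ and is at most $w$.

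Consider the function field $\overline\BF_p(\xi,\mu)$ defined by
$$\gamma_j+\xi+\kappa/\xi=\mu+1/\mu=:t .$$
It is the compositum of two quadratic extensions of $\overline\BF_p(t)$, branched at $\gamma_j\pm2\sqrt\kappa$ and at $\pm2$ respectively. These four points are distinct, so the field has degree $4$ over $\overline\BF_p(t)$ and genus $1$. The functions $\xi$ and $\mu$ have degree $2$, and their zeros and poles are the four points above $t=\infty$. They are multiplicatively independent modulo constants, as one sees by applying the automorphism $(\xi,\mu)\mapsto(\kappa/\xi,\mu)$ to a relation.

We apply Theorem \ref{thm:CZ} to $u=(\xi/\xi_0)^w$ and $v=\mu^{2w'}$, whose exponents are prime to $p$. It shows that each $w'$ occurs at $O(\max(w^{2/3},w^2/p))$ points of $O'$. Since $p^2-1$ has $O(p^\varepsilon)$ divisors, we obtain
$$w-50\ll p^\varepsilon\max(w^{2/3},w^2/p).$$
Together with $w\geqslant p^{1/7}$, this proves \eqref{eq:wlarge}.

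\textbf{Step III: Every orbit meets $\Pi$.}

Let $\mathbb T$ be the one-dimensional $\BF_p$-torus acting on the conic through $P$ by $(\xi,\eta)\mapsto(\theta\xi,\theta^{-1}\eta)$. The group $\mathbb T(\BF_p)$ is cyclic of order $p\pm1$ and contains $\lambda$. Put $e:=\#\mathbb T(\BF_p)/w\leqslant2p^{1/4}$. Then $\theta\mapsto\theta^eP$ is an $e$-to-one map from $\mathbb T(\BF_p)$ onto $O'$.

Fix a non-square $\epsilon_0\in\BF_p$. For $d\mid p-1$, let $C_d\subset\mathbb T\times\BG_{\mathrm m}\times\BA^2$ be the $\BF_p$-curve in the variables $(\theta,\nu,y,z)$ given by
$$t:=t_j(\theta^eP)=\nu^d+\nu^{-d},\qquad \epsilon_0y^2=D_j(t),\qquad z^2=L_j(t).$$
By \eqref{eq:tj}, over $\overline\BF_p$ this is the fibre product of four Galois covers of the affine $t$-line. Their degrees $2e,2d,2,2$ are prime to $p$. Their branch loci are contained in $\{\gamma_j\pm2\sqrt\kappa\}$, $\{\pm2\}$, $\{D_j=0\}$ and $\{L_j=0\}$, which are pairwise disjoint. The affine line has no non-trivial connected \'etale Galois cover of degree prime to $p$, so the four covers are linearly disjoint. Hence $C_d$ is smooth and geometrically irreducible. It has genus $O(ed)$ by the Riemann--Hurwitz formula, and Weil's bound gives $\#C_d(\BF_p)=p+O(ed\sqrt p)$.

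Consider the pairs $(Q,\mu)\in O'\times\BF_p^\times$ such that $t:=t_j(Q)$ satisfies
$$t=\mu+\mu^{-1},\quad t\notin\{\pm2,-a_j\},\quad D_j(t)\text{ is a non-square},\quad L_j(t)\text{ is a non-zero square}.$$
Each pair in which $\mu$ is a $d$-th power comes from $4ed$ points of $C_d(\BF_p)$, and all but $O(ed)$ points of $C_d(\BF_p)$ arise in this way. So there are $p/(4ed)+O(\sqrt p)$ such pairs. By M\"obius inversion, the number of pairs in which $\mu$ generates $\BF_p^\times$ is
$$\frac p{4e}\prod_{q\mid p-1}\Bigl(1-\frac1q\Bigr)+O(p^{1/2+\varepsilon}),$$
and this is positive.

Take such a pair, and apply \S\ref{se:conic} to the fibre of $x_j$ through $Q$. Its $\BF_p$-points are parametrized by $\xi\in\BF_p^\times$, and its constant $\kappa$ is a non-square by \eqref{eq:kappa}. The maps $\xi\mapsto\mu^2\xi$ and $\xi\mapsto\kappa/\xi$ generate a transitive group, so all $\BF_p$-points of this fibre lie in $O$. By \eqref{eq:meetPi}, one of them lies in $\Pi$.

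\textbf{Step IV: Normal subgroups.}

By Steps I and III, $\Gamma$ is transitive on $E$. Let $\Lambda$ be a normal subgroup as in (ii). By Step I, $\Pi$ lies in a single $\Lambda$-orbit $E_0$. Since $\Gamma$ permutes the $\Lambda$-orbits, any element which sends some point of $\Pi$ into $\Pi$ stabilizes $E_0$. This applies to $\sigma_1$ and $\sigma_3$.

For each $\epsilon\in\BF_p^\times$, the curve $\epsilon y^2=t^2-4$, $z^2=L_1(t)$ is geometrically irreducible of genus $1$. By Weil's bound and \eqref{eq:meetPi}, $\Pi$ contains a point where $t_1^2-4$ is a non-zero square, and a point where it is a non-square. By \S\ref{se:conic}, the first is fixed by $(\sigma_3\sigma_2)^{(p-1)/2}$ and the second by $(\sigma_3\sigma_2)^{(p+1)/2}$. So $\sigma_3\sigma_2$ stabilizes $E_0$. Thus $E_0$ is stable under $\Gamma$, and $E_0=E$. \qed

\section{Hidden integers}\label{se:hidden}

\subsection{Main result}
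The following theorem is the technical heart of the paper.

\begin{thm}\label{thm:hidden}
There exist a closed subscheme $\CG$ of an affine space over $\BZ$, a function $h\in\BQ[G]$, and functions $\varphi,\rho\in\BQ[G][1/h]$ with the following properties.
\begin{enumerate}
\item[(i)] The variety $G$ is smooth, geometrically integral and rational. The set $G(\BQ)$ is dense in $G(\Af)$, and $\CG(\Zh)\neq\varnothing$.
\item[(ii)] Every $g\in\CG(\BZ)$ satisfies $h(g)\neq0$ and $\dist(\varphi(g),\BZ)^2\leqslant\rho(g)$.
\item[(iii)] For every $k\in24\BZ$ and every $\varepsilon>0$, the set
$$\{g\in\CG(\BZ):|\varphi(g)-k|<\varepsilon,\ \rho(g)<\varepsilon\}$$
is dense in $\CG(\Zh)$.
\end{enumerate}
\end{thm}

The factor $24$ comes from our treatment of small primes and does no harm.

\subsection{A fibration lemma}
The next lemma is standard.

\begin{lem}\label{lem:fib}
Let $X\to B$ be a smooth morphism of $\BQ$-varieties with geometrically integral fibres. Suppose that the points $b\in B(\BQ)$ for which $X_b(\BQ)$ is dense in $X_b(\Af)$ form a dense subset of $B(\Af)$. Then $X(\BQ)$ is dense in $X(\Af)$.
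\end{lem}

\begin{proof}
Such a morphism induces an open map on adelic points \cite[Thm.~4.5]{Con}. So the image of a non-empty open set $W\subset X(\Af)$ contains a point $b$ as in the statement. Then $W\cap X_b(\Af)$ is non-empty and open in $X_b(\Af)$, hence contains a rational point.
\end{proof}

\subsection{Descent}
On the locus $s\ne0$ of $Y$, define $H>0$ by
$$H^2:=4+(a_1/s)^2+a_2^2+a_3^2 .$$

\begin{lem}\label{lem:descent}
At every point of $\CY(\BZ)$ with $x\neq0$ and $\Delta\neq0$, we have
$$\dist(a_1/s,\BZ)\leqslant 32H^2/|s| .$$
\end{lem}

\begin{proof}
We may assume $|s|>64H^2$, since otherwise the bound is trivial. The assertion only involves the parameters, so we may replace the point by one which minimizes $|x_1|+|x_2|+|x_3|$ in its $\Gamma$-orbit. No $x_i$ vanishes: otherwise $a_i^2-4$ would be a square, whence $a_i=\pm2$ and $\Delta=0$. By symmetry we may assume $|x_2|\leqslant|x_3|$.

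Minimality gives $x_i^2\leqslant|x_ix_i'|$. By \eqref{eq:vieta} and $H\geqslant2$,
$$x_3^2\leqslant x_1^2+x_2^2+H|x_1x_2|\leqslant H^2x_1^2x_2^2,$$
so that $|x_3/x_2|\leqslant H|x_1|$. Likewise
$$\frac{x_1^2}{|x_2x_3|}\leqslant\Bigl|\frac{x_2}{x_3}\Bigr|+\Bigl|\frac{x_3}{x_2}\Bigr|+|a_1|\leqslant 2H|x_1|+|a_1| .$$
Dividing \eqref{eq:markoff} by $x_2x_3$, we get
$$sx_1-a_1=\frac{x_1^2}{x_2x_3}+R,\qquad R:=\frac{x_2}{x_3}+\frac{x_3}{x_2}+\frac{a_2x_1}{x_2}+\frac{a_3x_1}{x_3},\qquad |R|\leqslant4H|x_1| .$$
Hence $|sx_1|\leqslant2|a_1|+6H|x_1|$. As $|s|\geqslant12H$, this gives $|x_1|\leqslant4|a_1/s|\leqslant4H$. Therefore $|sx_1-a_1|\leqslant x_1^2+4H|x_1|\leqslant32H^2$.
\end{proof}

\subsection{Producing integral points}\label{se:M}
Let $\CY^\circ\subset\CY$ be the open subscheme where $x\neq0$. If two of the $x_i$ vanish on $\CY$, so does the third, and \eqref{eq:markoff} is linear in the parameters. Hence $\CY^\circ$ is a Zariski locally trivial $\BA^3$-bundle over the complement of the three coordinate axes in $\BA^3_\BZ$. In particular $x_1:\CY^\circ\to\BA^1_\BZ$ is smooth with geometrically integral fibres.

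We enlarge $p_0$ so that $p_0\geqslant7$ and so that
\begin{equation}\label{eq:p0}
\text{for $p\geqslant p_0$ and $c\in\BF_p$, some point of $\CY^\circ(\BF_p)$ has $x_1=c$ and $\Delta\neq0$.}
\end{equation}
This is possible. If $c\neq0$, choose the $a_i$ with $\Delta/s\neq0$, then choose $x_2,x_3\neq0$ so that the left side of \eqref{eq:markoff} is non-zero, and solve for $s$. If $c=0$, take $x=(0,1,r)$, $a_1=-r-r^{-1}$ and $s=1$, with $r,a_2,a_3$ chosen so that $\Delta\neq0$. The same argument shows that $\Delta$ does not vanish identically on the fibre of $x_1$ over any $c\in\BQ$.

Let $\CM\subset(\CY^\circ)^4$ be the open subscheme of quadruples $y=(y_1,\dots,y_4)$ for which at least three of the $\Delta(y_\nu)$ are non-zero. It is stable under $\Gamma^4$. Put
$$\ell(y):=x_1(y_1)+\dots+x_1(y_4).$$

\begin{lem}\label{lem:points}
Let $\Sigma$ be a finite set of primes containing all $p<p_0$. Let $k\in\BZ[1/\Sigma]$ and $\varepsilon>0$. Let $O\subset M(\BQ_\Sigma)$ be an open set which contains a point with $\ell=k$. Then $O$ contains a point $y\in\CM(\BZ[1/\Sigma])$ with $\ell(y)=k$ such that, at each $y_\nu$,
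\begin{equation}\label{eq:real}
s\neq0,\qquad|a_1/s-x_1|<\varepsilon,\qquad H^2/|s|<\varepsilon .
\end{equation}
\end{lem}

\begin{proof}
We may assume $O=O_1\times\dots\times O_4$ with $O_\nu$ open in $Y^\circ(\BQ_\Sigma)$. The sets $x_1(O_\nu)$ are open and $\BZ[1/\Sigma]$ is dense in $\BQ_\Sigma$. So there are non-zero $c_\nu\in\BZ[1/\Sigma]\cap x_1(O_\nu)$ with sum $k$. It suffices to find points $y_\nu\in O_\nu\cap\CY^\circ(\BZ[1/\Sigma])$ with $x_1(y_\nu)=c_\nu$ which satisfy \eqref{eq:real}, and for which the $\Delta(y_\nu)$ are non-zero and pairwise coprime in $\BZ[1/\Sigma]$.

Suppose that $y_1,\dots,y_{\nu-1}$ have been found, and write $c=c_\nu$. Let $\Sigma'$ be the set of primes outside $\Sigma$ which divide $c\,\Delta(y_1)\cdots\Delta(y_{\nu-1})$, and put $R:=\BZ[1/(\Sigma\cup\Sigma')]$. Let $O'$ be the set of points of $Y^\circ(\BQ_{\Sigma\cup\Sigma'})$ with $x_1=c$ such that
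\begin{itemize}
\item the $\Sigma$-part lies in $O_\nu$ and has $\Delta\neq0$ at each place;
\item for $q\in\Sigma'$, the $q$-component lies in $\CY^\circ(\BZ_q)$ and has $\Delta\in\BZ_q^\times$.
\end{itemize}
This set is open in the fibre $x_1=c$. It is non-empty by \eqref{eq:p0}, the remark following it, and Hensel's lemma.

The projection of $O'$ to the $(x_2,x_3)$-plane is open. So it contains a pair of coprime elements of $R$: choose $x_2\neq0$ first, and then $x_3$ by the Chinese Remainder Theorem. As $c\in R^\times$, equation \eqref{eq:markoff} is now a linear equation in the parameters whose coefficients generate the unit ideal of $R$. Its solutions over $R$ are therefore dense in its solutions over $\BQ_{\Sigma\cup\Sigma'}$. Thus $O'$ contains an $R$-point. Every such point lies in $\CY^\circ(\BZ[1/\Sigma])$ and has the required coprimality.

Finally, the substitution $(a_1,s)\mapsto(a_1+Tc,s+T)$ preserves \eqref{eq:markoff}. Let $T\to\infty$ through integers divisible by high powers of the primes in $\Sigma\cup\Sigma'$. The point stays in $O'$, while $a_1/s\to c$, $H$ stays bounded, and $s\to\infty$. This gives \eqref{eq:real}.
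\end{proof}

\subsection{Parabolic flows}

\begin{lem}\label{lem:flow}
Let $y\in\CY(\BZ_p)$ satisfy $t_2\equiv2\bmod p^r$, where either $r=8$, or $r=1$ and $p\geqslant7$. Then $n\mapsto\tau^ny$ extends continuously from $\BZ$ to $\BZ_p$, and
$$x_1(\tau^ny)=c_0+c_1n+c_2\binom n2+\Phi(n).$$
Here $c_0,c_1,c_2$ are the successive differences of $x_1(\tau^ny)$ at $n=0$. The series $\Phi$ lies in $p^4\BZ_p\langle n\rangle$ in the first case, and in $p\BZ_p\langle n\rangle$ in the second.
\end{lem}

\begin{proof}
On the vector $(x_1,x_3,1)$, the map $\tau$ acts by a matrix $J\in\mathrm{GL}_3(\BZ_p)$ whose characteristic polynomial is $(T-1)^3$ modulo $p^r$. So $(J-1)^3\equiv0\bmod p^r$, and $J^n=\sum_j\binom nj(J-1)^j$ converges for $n\in\BZ_p$. Hence $x_1(\tau^ny)=\sum_jc_j\binom nj$ with $v_p(c_j)\geqslant r\lfloor j/3\rfloor$.

Let $m=\lfloor j/3\rfloor\geqslant1$. Then $v_p(j!)\leqslant(3m+1)/(p-1)$. So $v_p(c_j/j!)$ is at least $4m$ in the first case. In the second case it is at least $(3m-1)/6$, hence positive. In both cases it tends to infinity with $j$.
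\end{proof}

\subsection{Proof of Theorem \ref{thm:hidden}}\label{se:proofhidden}\hfill

\textbf{Step I: The variety $G$.}

Write $\CM$ as the complement in $\CY^4$ of the common zeros of functions $h_1,\dots,h_r$. Following Jouanolou \cite{Jou}, let
$$\CG_0:=\Bigl\{(y,z)\in\CY^4\times\BA^r_\BZ:\ \sum_lz_lh_l(y)=1\Bigr\}.$$
This is an affine scheme, and a Zariski locally trivial $\BA^{r-1}$-bundle over $\CM$. Its generic fibre $G$ is smooth, geometrically integral and rational.

The map $\ell$ is smooth. So every non-empty open subset of $M(\BQ_\Sigma)$ contains a point where $\ell$ takes a value in $\BZ[1/\Sigma]$. By Lemma \ref{lem:points}, $M(\BQ)$ is dense in $M(\Af)$. By Lemma \ref{lem:fib}, $G(\BQ)$ is dense in $G(\Af)$. We define
$$h:=\prod_{\nu=1}^4s(y_\nu),\qquad\varphi:=\sum_{\nu=1}^4\frac{a_1}s(y_\nu),\qquad\rho:=4\sum_{\nu=1}^4\Bigl(\frac{32H^2}s(y_\nu)\Bigr)^2 .$$

\textbf{Step II: Choosing the integral model.}

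For $p\geqslant p_0$ put $K_p:=\CG_0(\BZ_p)$. This is non-empty by \eqref{eq:p0}.

For $p<p_0$, let $\delta=5$ if $p\neq5$, and $\delta=2$ if $p=5$. Then $\delta\in\BZ_p^\times$, and $\beta_p:=\delta-\delta^{-1}$ generates the ideal $24\BZ_p$. Consider the point $y^0_p\in\CY^\circ(\BZ_p)$ given by
$$x=(0,1,\delta),\qquad(a_1,a_2,a_3,s)=(-\delta-\delta^{-1},\,0,\,\delta+\delta^{-1},\,2).$$
It has $t_2=2$. By \eqref{eq:vieta}, $\tau$ preserves the relation $x_3-x_1=\delta$ along its orbit and adds $\beta_p$ to $x_1$. So $x_1(\tau^ny_p^0)=\beta_pn$.

Let $V_p$ be the set of points of $\CY(\BZ_p)$ congruent to $y^0_p$ modulo $p^8$. By Lemma \ref{lem:flow}, for $y\in V_p$ the function $x_1(\tau^ny)$ lies in $\beta_pn+p^4\BZ_p\langle n\rangle$. As $v_p(\beta_p)\leqslant3$, Hensel's lemma gives
\begin{equation}\label{eq:small}
\{x_1(\tau^ny):n\in\BZ_p\}=24\BZ_p\qquad(y\in V_p).
\end{equation}
Let $K_p$ be a non-empty intersection of $G(\BQ_p)$ with a ball of the ambient affine space, chosen so that $y_\nu\in V_p$ and $\Delta(y_\nu)\neq0$ on $K_p$ for all $\nu$. It exists because $G(\BQ_p)\to M(\BQ_p)$ is surjective and the locus $\Delta\neq0$ is dense in $Y^\circ(\BQ_p)$.

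By the Chinese Remainder Theorem, there are a translation and a homothety of the ambient space, defined over $\BQ$ and invertible over $\BZ_p$ for all $p\geqslant p_0$, which turn all these balls into unit balls. Let $\CG$ be the closure of $G$ in the new coordinates. Then $\CG(\BZ_p)=K_p$ for every $p$, which completes the proof of (i).

If $g\in\CG(\BZ)$, then each $y_\nu$ lies in $\CY^\circ(\BZ)$ and has $\Delta\neq0$. So (ii) follows from Lemma \ref{lem:descent} and the Cauchy--Schwarz inequality.

\textbf{Step III: Prescribing $\ell$ one prime at a time.}

The group $\Gamma$ permutes the finite sets $\CY(\BZ/N\BZ)$, so its profinite completion $\widehat\Gamma$ acts continuously on each $\CY(\BZ_p)$. Let $k\in24\BZ$, and let $\Sigma$ be a finite set of primes containing all $p<p_0$. For each $p\in\Sigma$ let $y_p\in\CY(\BZ_p)^4$ be the image of a point of $K_p$. We claim that there is $\gamma\in\widehat\Gamma^4$ with
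\begin{equation}\label{eq:claim}
\ell(\gamma y_p)=k\qquad\text{for all }p\in\Sigma .
\end{equation}
The use of parabolic elements to separate primes is inspired by the work of Meiri and Puder \cite{MP}. For $p$-adic flows on Markoff surfaces, see also \cite{Jan}.

First let $p<p_0$. By Lemma \ref{lem:flow}, for $n\in\Zh$ the action of $\tau^n$ on a point of $V_p$ only depends on the component $n_p\in\BZ_p$. All four components of $y_p$ have $x_1\in24\BZ_p$. So by \eqref{eq:small}, an element $(\tau^n,1,1,1)$ achieves \eqref{eq:claim} for all $p<p_0$ at once.

We treat the remaining primes of $\Sigma$ in increasing order. Let $p\geqslant p_0$, and suppose that the equality holds at the smaller primes of $\Sigma$. Let $\Lambda_p\subset\widehat\Gamma$ be the normal subgroup acting trivially on $\CY(\BZ_q)$ for all $q<p$. It suffices to achieve the equality at $p$ using $\Lambda_p^4$.

On each fibre of $(x_2,a_1,a_2,a_3,s)$ in $\CY(\BZ/q^j\BZ)$, the element $\tau$ acts through the affine group of $(\BZ/q^j\BZ)^2$. The prime factors of the order of that group divide $q(q^2-1)$, and $p\nmid q(q^2-1)$ for $q<p$. Hence
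$$\tau^n\in\Lambda_p\qquad\text{for all $n$ in the factor $\BZ_p$ of $\Zh$}.$$
The elements of $\Gamma$ which act on $\CY(\BF_p)$ like an element of $\Lambda_p$ therefore form a normal subgroup containing $\tau^m$ for some $m$ prime to $p$. So Theorem \ref{thm:modp}~(ii) applies to it.

The current point $(y_1,\dots,y_4)$ at $p$ lies in $\CM(\BZ_p)$. After renumbering, $\Delta(y_\nu)$ is a unit for $\nu=1,2,3$. By Theorem \ref{thm:modp} we can move these three points by $\Lambda_p$ so that $t_2\equiv2\bmod p$. By Lemma \ref{lem:flow} and Theorem \ref{thm:modp}~(i),
$$\sum_{\nu=1}^3x_1(\tau^{n_\nu}y_\nu)+x_1(y_4)-k$$
is an element of $\BZ_p\langle n_1,n_2,n_3\rangle$ whose reduction is a sum of three polynomials of degree exactly $2$, one in each variable. A non-degenerate ternary quadratic form over $\BF_p$ takes every value at some non-zero vector. So, after completing squares, the reduction has a non-singular zero. By Hensel's lemma it lifts to a zero in $\BZ_p^3$. This proves the claim.

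\textbf{Step IV: Returning to integral points.}

Let $W\subset\CG(\Zh)$ be non-empty and open. We may assume that $W=\prod_{p\in\Sigma}W_p\times\prod_{p\notin\Sigma}K_p$, with $\Sigma$ as in Step III. The image $W'$ of $\prod_{p\in\Sigma}W_p$ in $M(\BQ_\Sigma)$ is open. Pick $y\in W'$. There is an integer $N$ such that $W'$ contains every point of $\prod_{p\in\Sigma}\CY(\BZ_p)^4$ congruent to $y$ modulo $N$.

Take $\gamma$ as in \eqref{eq:claim}, and choose $\gamma_0\in\Gamma^4$ acting like $\gamma$ modulo $N$. Then the open set $\gamma_0W'$ contains $\gamma y$. By Lemma \ref{lem:points} it contains a point $y'\in\CM(\BZ[1/\Sigma])$ with $\ell(y')=k$ which satisfies \eqref{eq:real}, with $\varepsilon$ as small as we wish. Thus $|\varphi(y')-k|$ and $\rho(y')$ are as small as we wish.

The functions $\varphi$ and $\rho$ only depend on the parameters. So they take the same values at
$$y'':=\gamma_0^{-1}y'\in W'\cap\CM(\BZ[1/\Sigma]).$$
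The fibre of $\CG_0$ over $y''$ is an affine space over $\BZ[1/\Sigma]$ which meets $\prod_{p\in\Sigma}W_p$. It therefore has a $\BZ[1/\Sigma]$-point in this open set. That point lies in $W\cap\CG(\BZ)$, which proves (iii). \qed

\section{Inequalities and denominators}\label{se:ineq}
This section provides two tools. The first turns real inequalities into equations. The second is an inequality which has no integral solution, but has many solutions as soon as one variable has a denominator.

\subsection{Quadric fibrations}
We use the classical theorem of Eichler and Kneser (cf. \cite[Thm.~6.1]{CTX}), together with the Hasse--Minkowski theorem. If $Q$ is a non-degenerate indefinite quadratic form over $\BQ$ in at least four variables, then the rational points of the quadric $Q=1$ are dense in its $\Af$-points.

\begin{prop}\label{prop:ineq}
Let $\CB$ be a closed subscheme of an affine space over $\BZ$, with $B$ smooth and geometrically rational. Let $\Omega\subset B(\BR)$ be a finite union of finite intersections of sets $\{F>0\}$ with $F\in\BQ[B]$. There are an affine scheme $\CX$ of finite type and a morphism $\CX\to\CB$ such that:
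\begin{enumerate}
\item[(i)] $X\to B$ is smooth with geometrically integral fibres, and $X$ is geometrically rational;
\item[(ii)] the images of $X(\BR)$, $\CX(\BZ_p)$ and $\CX(\BZ)$ are $\Omega$, $\CB(\BZ_p)$ and $\CB(\BZ)\cap\Omega$ respectively;
\item[(iii)] for $b\in B(\BQ)\cap\Omega$, the set $X_b(\BQ)$ is dense in $X_b(\Af)$.
\end{enumerate}
\end{prop}

\begin{proof}
By distributivity, $\Omega=\bigcap_i\bigcup_j\{F_{ij}>0\}$, and we may take the $F_{ij}$ with integer coefficients. Define $\CX$ over $\CB$ by one equation for each $i$, in new variables $z_{ij}$ and $v_{i1},\dots,v_{i4}$:
\begin{equation}\label{eq:quadric}
\sum_jF_{ij}z_{ij}^2-v_{i1}^2-v_{i2}^2-v_{i3}^2-v_{i4}^2=1 .
\end{equation}
Euler's identity shows that $X\to B$ is smooth. Each fibre is a product of an affine space and of non-degenerate affine quadrics in at least four variables. Over $\overline\BQ$, equation \eqref{eq:quadric} is linear in $v_{i1}+\sqrt{-1}\,v_{i2}$. This gives (i).

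Equation \eqref{eq:quadric} has a real solution exactly when some $F_{ij}$ is positive. In that case its left side is indefinite, whence (iii). It always has a solution over $\BZ_p$, because $-1$ is a sum of four squares in $\BZ_p$. If some $F_{ij}$ is a positive integer, take $z_{ij}=1$ and the other $z_{ij'}=0$, and write $F_{ij}-1$ as a sum of four squares. This gives (ii).
\end{proof}

\subsection{A gap in the values of binary forms}
Put $Q_a(\xi,\eta):=\xi^2-a\xi\eta+\eta^2$ and
$$\Theta:=\{(a,\xi,\eta)\in\BR^3:\ 2-a<Q_a(\xi,\eta)<0\}.$$

\begin{prop}\label{prop:gap}\hfill
\begin{enumerate}
\item[(i)] We have $\Theta\cap\BZ^3=\varnothing$.
\item[(ii)] Let $a_0\in\BQ\setminus\BZ$, $v_0\in\BQ^2$ and $N\geqslant1$. Then $\Theta$ meets $(a_0,v_0)+N\BZ^3$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) This is the classical descent. Let $a\geqslant3$ be an integer and let $n<0$ be a value of $Q_a$ on $\BZ^2$. Choose a representation with $0<\eta\leqslant\xi$ and $\xi+\eta$ minimal. The other root $\xi'=a\eta-\xi$ satisfies $\xi\xi'=\eta^2-n>0$, so $\xi'\geqslant\xi$ by minimality. Thus $\eta\leqslant\xi\leqslant a\eta/2$. On this range $Q_a$ is decreasing in $\xi$, so $n\leqslant Q_a(\eta,\eta)\leqslant2-a$.

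(ii) Moving $v_0$ in its class, we may assume that $n_0:=Q_{a_0}(v_0)\neq0$. Let $\Sigma$ be the set of primes dividing $N$ or a denominator of $a_0$ or $v_0$. The linear map $g_a(\xi,\eta):=(\eta,a\eta-\xi)$ has determinant $1$ and preserves $Q_a$. For $p\in\Sigma$ and $m\geqslant1$, put
$$I_p(m):=\{w\in\BQ_p^2:\ g_a^mw\in v_0+N\BZ_p^2\text{ for some }a\in a_0+N\BZ_p\}.$$
If $a_0\in\BZ_p$, then $I_p(m)$ contains the coset $g_{a_0}^{-m}v_0+N\BZ_p^2$. We claim that if $|a_0|_p>1$, then $I_p(m)$ contains a ball whose radius tends to infinity with $m$.

The map $\lambda\mapsto\lambda+\lambda^{-1}$ is an isometric bijection of $\{\lambda\in\BQ_p:|\lambda|_p>1\}$ onto itself. Write $a_0=\lambda_0+\lambda_0^{-1}$ accordingly. For $a=\lambda+\lambda^{-1}$, put $l_\lambda(\xi,\eta):=\eta-\lambda\xi$. Then
$$Q_a=l_\lambda\,l_{1/\lambda},\qquad l_\lambda\circ g_a=\lambda^{-1}l_\lambda .$$
Let $l_0:=l_{\lambda_0}(v_0)\neq0$. A vector $v$ with $Q_a(v)=n_0$ is determined by $\lambda$ and $l_\lambda(v)$, and depends continuously on them. So there is a group $U=1+p^r\BZ_p$, with $r\geqslant1$, such that
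\begin{equation}\label{eq:U}
\lambda\in\lambda_0U,\quad l_\lambda(v)\in l_0U,\quad Q_a(v)=n_0\quad\Longrightarrow\quad(a,v)\in(a_0,v_0)+N\BZ_p^3 .
\end{equation}
Put $\beta:=-l_0/(1-\lambda_0^{-2})$, and take any
$$w=(\xi,\eta)\in\beta\lambda_0^{m-1}U\times\beta\lambda_0^{m-2}U .$$
Define $a:=\xi/\eta+\eta/\xi-n_0/(\xi\eta)$, so that $Q_a(w)=n_0$. For large $m$ the last term is uniformly small, and so $a=\lambda+\lambda^{-1}$ with $\lambda\in(\xi/\eta)U=\lambda_0U$. Then
$$l_\lambda(w)=-\lambda\xi\Bigl(1-\frac\eta{\lambda\xi}\Bigr)\in l_0\lambda_0^mU,\qquad\text{hence}\qquad l_\lambda(g_a^mw)\in l_0U .$$
By \eqref{eq:U}, $w\in I_p(m)$. This proves the claim.

At least one $p\in\Sigma$ has $|a_0|_p>1$. So the points of $\BZ[1/\Sigma]^2$ lying in all the $I_p(m)$ include a coset of $c_m\BZ^2$, where $c_m$ is a positive rational number tending to $0$. For large $m$ one of these points $w=(\xi,\eta)$ has $0<\xi,\eta<1$. Fix $m$ and $w$.

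For each $p\in\Sigma$, the values of $a$ witnessing $w\in I_p(m)$ form a non-empty open set. So there are arbitrarily large $a\in\BZ[1/\Sigma]$ lying in all these sets. For such $a$ we have $(a,g_a^mw)\in(a_0,v_0)+N\BZ^3$. Since $0<\xi\eta<1$, the number
$$Q_a(g_a^mw)=\xi^2+\eta^2-a\xi\eta$$
lies strictly between $2-a$ and $0$ once $a$ is large.
\end{proof}

\section{Recursively enumerable sets}\label{se:re}
In this section we prove Theorem \ref{thm:re}. Let $\CG,h,\varphi,\rho$ be as in Theorem \ref{thm:hidden}. They are fixed once and for all, and do not depend on $A$.

\textbf{Step I: A Diophantine definition.}

By \cite{Mat}, one can compute from a program enumerating $A$ an integer polynomial $F_0$ such that
$$A=\{u\in\BZ^n:F_0(u,y)=0\text{ for some }y\in\BZ^l\}.$$
Put $m:=2l$. Let $F(u,k_1,\dots,k_m)$ be a non-zero multiple, with integer coefficients, of
$$F_0\Bigl(u,\frac{k_1}{24},\dots,\frac{k_l}{24}\Bigr)^2+\sum_{i=1}^l\Bigl(\frac{k_{l+i}}{24}-\Bigl(\frac{k_i}{24}\Bigr)^4\Bigr)^2 .$$
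A rational number $y$ with $24y^4\in\BZ$ is an integer. So for $u\in\BZ^n$,
\begin{equation}\label{eq:F}
u\in A\iff F(u,\cdot)\text{ has a zero in }\BZ^m\iff F(u,\cdot)\text{ has a zero in }(24\BZ)^m .
\end{equation}
Choose integers $C,d\geqslant1$ such that $P(u,\phi):=C(1+\|u\|^2+\|\phi\|^2)^d$ satisfies
\begin{equation}\label{eq:lip}
|F(u,\phi)-F(u,k)|^2\leqslant\tfrac14P(u,\phi)\max_j|\phi_j-k_j|^2
\end{equation}
for all real $u,\phi,k$ with $\max_j|\phi_j-k_j|\leqslant1$. Here $\|\cdot\|$ is the Euclidean norm.

\textbf{Step II: The scheme $\CX$.}

Let $\CB:=\BA^n\times\CG^m\times\BA^3$, with points $(u;g_1,\dots,g_m;e,\xi,\eta)$, and put $\phi:=(\varphi(g_1),\dots,\varphi(g_m))$. Let $\Omega_1\subset B(\BR)$ be defined by
$$F(u,\phi)^2<\tfrac14,\qquad h(g_j)\neq0,\qquad\rho(g_j)P(u,\phi)<1\qquad(1\leqslant j\leqslant m).$$
After multiplication by even powers of the $h(g_j)$, these are strict polynomial inequalities.

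Let $w_1,\dots,w_r$ be the list of all affine coordinates of $u,g_1,\dots,g_m$, and put $w_0:=0$. Define
$$\Omega_2:=\bigcup_{i=0}^r\{(e+w_i,\xi,\eta)\in\Theta\},\qquad\Omega:=\Omega_1\cup\Omega_2 .$$
Let $\CX\to\CB$ be given by Proposition \ref{prop:ineq}, and let $f$ be its composite with the projection to $\BA^n$. This construction is effective. Since $\Theta$, $G(\BR)$ and $\CG(\Zh)$ are non-empty, Proposition \ref{prop:ineq} gives assertion (i).

\textbf{Step III: Integral points lie over $A$.}

Consider a point of $\CB(\BZ)\cap\Omega$. By Proposition \ref{prop:gap}~(i) it is not in $\Omega_2$, so it is in $\Omega_1$. By Theorem \ref{thm:hidden}~(ii) there are integers $k_j$ with
$$|\phi_j-k_j|^2\leqslant\rho(g_j)<1/P(u,\phi)\leqslant1 .$$
By \eqref{eq:lip} we get $|F(u,k)|<\frac12+\frac12$, so $F(u,k)=0$. By \eqref{eq:F}, $u\in A$. Thus $f(\CX(\BZ))\subset A$.

In particular, for $u\in\BZ^n\setminus A$ the fibre $\CX_u$ has no integral point. It has points over $\BR$ and over $\Zh$, so $X_u$ fails \SA{} off $\infty$.

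\textbf{Step IV: Approximation in the other fibres.}

Let $u\in\BQ^n$ with $u\in A$ or $u\notin\BZ^n$. We show that $B_u(\BQ)\cap\Omega$ is dense in $B_u(\Af)$. It is enough to find a point of it in an open set of the form
$$W\times\bigl((e_0,v_0)+N\Zh^3\bigr),$$
where $W\subset G(\Af)^m$ is non-empty and open, $e_0\in\BQ$ and $v_0\in\BQ^2$. By Theorem \ref{thm:hidden}~(i), $W$ contains a rational point $g=(g_1,\dots,g_m)$. There are two cases.

Suppose first that some coordinate $w_i(u,g)$ is not an integer. Then one of $e_0+w_0$ and $e_0+w_i$ is not an integer. By Proposition \ref{prop:gap}~(ii), there is $(e,\xi,\eta)\in(e_0,v_0)+N\BZ^3$ such that $(u;g;e,\xi,\eta)\in\Omega_2$.

Suppose now that all the $w_i(u,g)$ are integers. Then $u\in A$, and $W\cap\CG(\Zh)^m$ is non-empty and open. By \eqref{eq:F}, there is $k\in(24\BZ)^m$ with $F(u,k)=0$. By Theorem \ref{thm:hidden}~(iii), $W$ contains points $g'\in\CG(\BZ)^m$ for which all the $|\varphi(g_j')-k_j|$ and $\rho(g_j')$ are arbitrarily small. When they are small enough, $(u;g';e_0,v_0)\in\Omega_1$.

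This proves the density. By Proposition \ref{prop:ineq}~(iii) and Lemma \ref{lem:fib}, $X_u(\BQ)$ is dense in $X_u(\Af)$. Together with Step III, this gives assertion (iii). If $u\in A$, then $X_u(\BQ)$ meets the non-empty open set $\CX_u(\Zh)$, and assertion (ii) follows.

\textbf{Step V: The total space.}

If $A$ is dense in $\Zh^n$, then $A\cup(\BQ^n\setminus\BZ^n)$ is dense in $(\Af)^n$. So $X$ satisfies \SA{} off $\infty$ by Step IV and Lemma \ref{lem:fib}. Conversely, suppose that $X$ satisfies \SA{} off $\infty$. Then $\CX(\BZ)$ is dense in $\CX(\Zh)$. By (i), the image of the compact set $\CX(\Zh)$ contains $\BZ^n$, so it is all of $\Zh^n$. Hence $A=f(\CX(\BZ))$ is dense in $\Zh^n$. This proves (iv). \qed

\section{Failure of purity}\label{se:purity}

\subsection{Proof of Theorem \ref{thm:hasse}}
Let $A\subset\BZ^c$ be the set of vectors which vanish modulo some prime. It is recursively enumerable. It is dense in $\Zh^c$, because $(1+N)u\in A$ for all $u\in\BZ^c$ and $N\geqslant1$. Take $f:\CX\to\BA^c_\BZ$ from Theorem \ref{thm:re}. Then (i) holds.

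The scheme $\CU$ contains the fibre over $(1,0,\dots,0)$, so it has points over $\BR$ and over every $\BZ_p$. A point of $\CU(\BZ)$ would map to a vector of $A$ which is non-zero modulo every prime, and there is no such vector. This proves (ii).

By Min\v chev's theorem \cite{Min}, a smooth geometrically integral variety with adelic points which satisfies \SA{} off a finite set is geometrically simply connected. This applies to $X$. The same conclusion holds for $U$ by Zariski--Nagata purity.

It remains to compute the Brauer groups. We use two standard facts about smooth integral varieties in characteristic zero (cf. \cite[Chap.~3]{CTS}).
\begin{enumerate}
\item[(a)] Removing a closed subset of codimension at least $2$ does not change the Brauer group.
\item[(b)] Let $V'\to V$ be smooth with geometrically integral fibres. If $\Br(\BQ(V))$ surjects onto the Brauer group of the generic fibre, then $\Br(V)$ surjects onto $\Br(V')$. Indeed, residues at codimension one points of $V$ inject into residues on $V'$.
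\end{enumerate}
The hypothesis of (b) holds when the generic fibre is an affine space. It also holds when the generic fibre is the product of an affine space and a non-degenerate affine quadric in at least four variables. Such a variety has, geometrically, only constant units and trivial Picard and Brauer groups (cf. \cite[\S5]{CTX}), so the Hochschild--Serre spectral sequence applies.

The complement of $M$ in $(Y^\circ)^4$ has codimension $2$. So by \S\ref{se:M}, \S\ref{se:proofhidden} and \eqref{eq:quadric}, both $X$ and $U$ are obtained from an affine space by finitely many operations of types (a) and (b). Hence $\Br(\BQ)$ surjects onto $\Br(X)=\Br(U)$. The map is injective since $X(\BQ)\neq\varnothing$. \qed

\subsection{Proof of Theorem \ref{thm:main}}
We construct $X$ satisfying \SA{} off $\infty$. We may therefore enlarge $S$, and we assume that $S_0:=S\setminus\{\infty\}$ is non-empty of even cardinality. Put $\pi:=\prod_{p\in S_0}p$. Let $(\alpha,\beta)$ be the quaternion algebra over $\BQ$ ramified exactly at $S_0$.

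Let $A\subset\BZ^c$ be the set of vectors which vanish modulo some prime outside $S_0$. It is recursively enumerable, and it is dense in $\Zh^c$ since it contains all $(1+N\pi)u$. Let $f:\CX_1\to\BA^c_\BZ$ be given by Theorem \ref{thm:re}. Put $Z_1:=f^{-1}(0)\subset X_1$ and $\CU_1:=\CX_1\setminus f^{-1}(0)$. We now modify $X_1$ so as to force integrality at the primes of $S_0$.

For $p\in S_0$ choose $x_p\in\CU_1(\BZ_p)$. Let $w_1,\dots,w_r$ be affine coordinates on $\CX_1$, translated by integers so that $w_i(x_p)\in p\BZ_p$ for all $i$ and all $p\in S_0$. Let $X_2\subset X_1\times(\BP^3)^r$ be defined by requiring, in the $i$-th factor,
\begin{equation}\label{eq:padic}
v_0^2-\alpha v_1^2-\beta v_2^2+\alpha\beta(w_i^2+\pi)v_3^2=0,\qquad(v_0,v_1,v_2)\neq0 .
\end{equation}
The morphism $X_2\to X_1$ is smooth with geometrically integral fibres. Its fibres over rational points are products of smooth projective quadrics with real points, so they satisfy the Hasse principle and weak approximation. By Lemma \ref{lem:fib}, $X_2(\BQ)$ is dense in $X_2(\Af)$.

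At a place outside $S_0$, equation \eqref{eq:padic} has a solution with $v_3=0$. Now let $p\in S_0$.
\begin{itemize}
\item If $w_i\in p\BZ_p$, then $w_i^2+\pi$ has valuation $1$. The quaternary form in \eqref{eq:padic} then has non-square discriminant, so it is isotropic over $\BQ_p$.
\item If $w_i\notin\BZ_p$, then $w_i^2+\pi\in w_i^2(1+p^3\BZ_p)$ is a non-zero square. The form is then the norm form of $(\alpha,\beta)$, which is anisotropic over $\BQ_p$.
\end{itemize}
So the image of $X_2(\BQ_p)$ in $X_1(\BQ_p)$ contains $x_p$ and is contained in $\CX_1(\BZ_p)$.

The variety $X_2$ is quasi-projective. By \cite{Jou}, there is a torsor $X\to X_2$ under a vector bundle with $X$ affine. By Lemma \ref{lem:fib}, $X$ satisfies \SA{} off $\infty$, hence off $S$. The preimage $Z\subset X$ of $Z_1$ is smooth of codimension $c$. Put $U:=X\setminus Z$.

Let $W\subset U(\RA^S)$ be the preimage of $\prod_{q\notin S}\CU_1(\BZ_q)$. It is open. It is non-empty, as we see by taking $v_3=0$ in \eqref{eq:padic}. Moreover $U$ has points at all places of $S$, so $W$ lies in the image of $U(\RA)$. A rational point in $W$ would map to a point $x\in\CX_1(\BZ)$ such that $f(x)$ is non-zero modulo every prime outside $S_0$. This contradicts $f(x)\in A$. Hence $U$ does not satisfy \SA{} off $S$. \qed

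\subsection{Proof of Corollary \ref{cor:undec}}
For (i), apply Theorem \ref{thm:re}~(iii) to a recursively enumerable set $A\subset\BZ$ which is not recursive.

For (ii), given a Turing machine, let $A=\BZ^2$ if it halts. Otherwise let $A$ be the set of vectors in $\BZ^2$ which vanish modulo some prime. A program enumerating $A$ can be computed from the machine. In both cases the variety $X$ of Theorem \ref{thm:re} satisfies \SA{} off $\infty$. Put $Z:=f^{-1}(0)$.

If the machine does not halt, then $X\setminus Z$ fails \SA{} off $\infty$, as in the proof of Theorem \ref{thm:hasse}. If it halts, then every fibre over a rational point satisfies \SA{} off $\infty$, and so does $\BA^2\setminus\{0\}$ by \cite{CX,Wei}. Then $X\setminus Z$ satisfies \SA{} off $\infty$ by Lemma \ref{lem:fib}. An algorithm as in (ii) would thus solve the halting problem.

For (iii), list all residue classes of $\BZ$. Let $u_j$ be the least positive member of the $j$-th class having at least $j$ distinct prime factors. The set $A:=\{u_j:j\geqslant1\}$ is recursively enumerable and dense in $\Zh$. For each $r$, only finitely many of its elements have at most $r$ prime factors. We conclude by Theorem \ref{thm:re}. \qed

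\end{document}
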